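\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fM}{\mathfrak{M}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\title[Manifolds of polynomial growth as leaves]{Realization of manifolds of polynomial growth as leaves of smooth foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

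\begin{document}

\begin{abstract}
It is proved that a Riemannian manifold of bounded geometry and polynomial growth is quasi-isometric to a leaf of a $C^\infty$ foliation of a closed manifold if it has at most $\exp(CR^\alpha)$ patterns of radius $R$ for some $\alpha<1$. Conversely, a leaf of polynomial growth and linear filling length satisfies such a bound for every $\alpha>1$. For these manifolds, one exponent thus decides Sullivan's realization problem, except at its critical value.
\end{abstract}

\maketitle

\section{Introduction}\label{s: intro}

In the seventies, Sondow \cite{Sondow} and Sullivan \cite{Sullivan} asked which manifolds occur as leaves of foliations of closed manifolds. In codimension one, every open surface does, by a theorem of Cantwell and Conlon \cite{CC}, whereas Ghys \cite{Ghys} and Inaba \emph{et al.} \cite{INTT} found manifolds of higher dimension that do not.

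We study the geometric form of this question. A leaf inherits a metric of bounded geometry, well defined up to quasi-isometry, and one asks which quasi-isometry types arise. Here a \emph{quasi-isometry} is a diffeomorphism that distorts the length of tangent vectors by a bounded factor. The main known results are obstructions. Those of Phillips and Sullivan \cite{PS} and Januszkiewicz \cite{Jan} involve the topology of the ambient manifold, and that of Schweitzer \cite{Schweitzer} concerns codimension one. Attie and Hurder \cite{AH} found an obstruction for $C^1$ foliations of any codimension, which Zeghib \cite{Zeghib} adapted to surfaces. Roughly speaking, a leaf cannot have superexponentially many different simply connected pieces of radius $R$, because holonomy separates points at most exponentially fast.

All obstructions disappear if the ambient space need not be a manifold. \'Alvarez L\'opez and Barral Lij\'o \cite{AB1,AB2} realized every (repetitive) connected manifold of bounded geometry as a leaf of a (minimal) matchbox manifold without holonomy. Whether a matchbox manifold fits inside a smooth foliation is a separate problem, studied by Clark and Hurder \cite{CH,Hurder}. For smooth foliations of closed manifolds, we know of no earlier sufficient condition that applies to a broad class of quasi-isometry types.

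Our main result provides one: for manifolds of polynomial growth, the obstruction of Attie and Hurder is nearly the only one. Cover $M$ by charts of uniform size with finitely many different changes of coordinates, and count the patterns that these charts form in balls of radius $R$. The \emph{complexity exponent} $\kappa(M)$ is the infimum of the numbers $\alpha$ such that, for some atlas of this kind, there are at most $\exp(CR^\alpha)$ patterns (Definition~\ref{d: kappa}). It is a quasi-isometry invariant. \emph{Polynomial growth} is always meant uniformly: $\sup_x\vol B(x,R)$ is bounded by a polynomial in $R$.

\begin{thm}\label{t: main}
Let $M$ be a connected Riemannian manifold of bounded geometry and polynomial growth. If $\kappa(M)<1$, then $M$ is quasi-isometric to a leaf of a $C^\infty$ foliation of a closed manifold. The closure of this leaf is a matchbox manifold without holonomy, which can be chosen minimal if $M$ has a repetitive atlas of exponent less than one.
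\end{thm}

Nothing is assumed about the dimension or the topology of $M$. For example, take a Penrose tiling, or any tiling of $\R^n$ with polynomially many patches of radius $R$ up to translation, and form the connected sum, in every tile, with a closed manifold depending only on its prototile. Theorem~\ref{t: main} applies to the resulting manifold. It also applies to every covering of a closed manifold, regular or not, whose Schreier graph has polynomial growth and polynomially many balls of radius $R$.

The converse needs some control of holonomy. We say that $M$ has \emph{linear filling length} if, for some $C$, every loop of length $l$ can be contracted through based loops of length at most $C(l+1)$. This holds for $\R^n$ and for simply connected nilpotent Lie groups (see \cite{GHR}), and it is preserved by the above connected sums when the summands are simply connected.

\begin{thm}\label{t: converse}
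Let $M$ be a connected Riemannian manifold of polynomial growth and linear filling length. If $M$ is quasi-isometric to a leaf of a $C^\infty$ foliation of a closed manifold, then $\kappa(M)\le1$.
\end{thm}

So a manifold of bounded geometry, polynomial growth and linear filling length is a leaf if $\kappa<1$, and is a non-leaf in every codimension if $\kappa>1$. The second case does occur, and therefore the bound in Theorem~\ref{t: main} cannot be raised.

\begin{thm}\label{t: examples}
For every $\alpha>1$, there is a metric on $\R^3$ of bounded geometry, polynomial growth and linear filling length with $\kappa=\alpha$.
\end{thm}

We do not decide the case $\kappa=1$, and we make no attempt to keep the codimension small.

The proof of Theorem~\ref{t: main} has three steps. First, we show that any coloring of $\Z^D$ with at most $\exp(CR^\alpha)$ patterns, $\alpha<1$, can be read along a bounded orbit of a $C^\infty$ action of $\Z^D$ (Theorem~\ref{t: action}). This is a partial converse of the counting argument used by Katok and Thouvenot \cite{KT} to obstruct smooth models. Information is stored in binary digits, as in Moore's generalized shifts \cite{Moore}, and the generators commute because they are limits of conjugates of a fixed action, as in the method of Anosov and Katok \cite{AK}.

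Second, we embed the nerve of an atlas of $M$ in a lattice (Proposition~\ref{p: embedding}). Embeddings of graphs of polynomial growth were obtained by Krauthgamer and Lee \cite{KL} and, with almost linear compression, by Bernshteyn and Yu \cite{BY}; see also \cite{Petrunin} for manifolds. The new point is that our embedding creates few additional patterns. Its construction uses ideas from Assouad's embedding theorem \cite{Assouad}, from Papasoglu's bound for the asymptotic dimension \cite{Papasoglu}, and from distributed algorithms \cite{AGLP,Linial}. The same technique, combined with the argument of Attie and Hurder, gives Theorem~\ref{t: converse}.

Third, we place $M$ in an orbit of the suspension of the action, and we close up the ambient manifold with Thurston's theorem (Section~\ref{s: realization}).

\section{Preliminaries}\label{s: prelim}

We use the sup norm on $\R^D$ and $\Z^D$. The open Euclidean ball of center $0$ and radius $s$ in $\R^n$, $n=\dim M$, is denoted by $B_s$.

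\subsection{Labeled graphs}\label{ss: graphs}

A \emph{labeled graph} is a connected simple graph $X$ whose vertices and oriented edges have labels in a finite ordered set, so that edges with the same origin have different labels. We identify $X$ with its vertex set, with path metric $d$ and closed balls $B(x,R)$. A path from $x$ is determined by its word of labels. Ordering words by length and then lexicographically, we get a canonical order on the vertices, as seen from $x$. The graph has \emph{polynomial growth} if there is a positive integer $b$ such that
\begin{equation}\label{growth}
|B(x,R)|\le R^b\qquad(x\in X,\ R\ge2)\;.
\end{equation}

The \emph{$R$-pattern} at $x$ is the isomorphism class of the pointed labeled graph $(B(x,R),x)$, and $p_X(R)$ denotes the number of $R$-patterns. We say that $X$ \emph{has exponent} $\alpha>0$ if $p_X(R)\le\exp(CR^\alpha)$ for some $C$ and all $R\ge1$, and that $X$ is \emph{repetitive} if every pattern occurs on a relatively dense set. A construction is a \emph{rule of radius $R$} if its output at any vertex depends only on the $R$-pattern there. The same terms are used for \emph{colorings}, which are maps from $\Z^D$ to finite sets, with cubes instead of balls.

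\subsection{The complexity exponent}\label{ss: kappa}

\begin{defn}\label{d: kappa}
An \emph{atlas of finite type} of $M$ consists of a labeled graph $X$ and $C^\infty$ open embeddings $\xi_x:B_3\to M$ ($x\in X$) such that:
\begin{enumerate}[(a)]
\item the sets $\xi_x(B_1)$ cover $M$, and the differentials of the maps $\xi_x^{\pm1}$ are uniformly bounded;
\item different vertices $x$ and $y$ are adjacent just when $\xi_x(B_3)$ meets $\xi_y(B_3)$; and
\item the label of an edge $(x,y)$ determines the map $\xi_y^{-1}\xi_x$, including its domain.
\end{enumerate}
Exponents and repetitivity of the atlas refer to $X$. Let $\kappa(M)\in[0,\infty]$ be the infimum of the exponents of the atlases of finite type of $M$.
\end{defn}

Quasi-isometries carry atlases of finite type to atlases of finite type, so they preserve $\kappa$. Comparing volumes, we see that $X$ has polynomial growth if $M$ does.

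\subsection{Smooth maps}\label{ss: smooth}

We need the following case of Whitney's extension theorem \cite{Whitney}. Let $Z\subset\R^N$ be bounded, and let $f_z$ ($z\in Z$) be a bounded family of affine maps whose linear parts agree whenever $|z-z'|$ is less than some fixed positive number. If $|f_{z'}(z')-f_z(z')|\le C_r|z-z'|^r$ for every $r$, then some $C^\infty$ map on $\R^N$ has the same Taylor series as $f_z$ at every $z\in Z$.

Let $\|f\|_r$ be the supremum of the derivatives of $f$ of orders $0,\dots,r$, and let $[f]_r$ be the maximum of $1$ and the numbers $\sup|D^if|^{1/i}$ for $1\le i\le r$. By the chain rule,
\begin{equation}\label{chain rule}
[f\circ g]_r\le C_r\,[f]_r\,[g]_r\;.
\end{equation}

\begin{lem}\label{l: derivatives}
Let $(s_n)_{n\in\Z}$ be a bounded orbit of a $C^\infty$ diffeomorphism $S$ of $\R^N$, with $|DS^t(s_n)|\le\exp(C|t|^\gamma)$ for some $\gamma>0$ and all $n$ and $t$. There are constants $C_r$ such that, for $P\ge1$ and $|t|\le P$, we have $[S^t]_r\le\exp(C_rP^\gamma)$ on the ball of center $s_n$ and radius $\exp(-C_0P^\gamma)$.
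\end{lem}

\begin{proof}
Let $\Theta=\exp(C'P^\gamma)\ge P$ with $C'$ large, and let $L_t=DS^t(s_n)$. For $0\le t<P$, the map
\[
v\mapsto\Theta^5L_{t+1}^{-1}\big(S(s_{n+t}+\Theta^{-5}L_tv)-s_{n+t+1}\big)
\]
is tangent to the identity at $0$, and its derivatives of any order $i\ge2$ are $O(\Theta^{6-4i})=O(\Theta^{-2})$ for $|v|\le2$. So a composite of at most $\Theta$ such maps is uniformly $C^r$ bounded for $|v|\le1$. The composite of the first $t$ maps is $S^t$, written in affine coordinates of distortion at most $\Theta^6$. The case $t<0$ is symmetric.
\end{proof}

\subsection{Foliations}\label{ss: foliations}

We refer to \cite{CandelConlon} for foliations and foliated spaces. A \emph{matchbox manifold} is a compact connected foliated space with totally disconnected transversals.

We use Thurston's theorem \cite{Thurston} in the following relative form (see \cite[Section~1.1]{Meigniez}). Let $\gamma$ be a $C^\infty$ Haefliger structure of codimension at least two on a closed manifold $W$. Suppose that some epimorphism from $TW$ to the normal bundle of $\gamma$ agrees with the differential of $\gamma$ near a compact set. Then $W$ has a $C^\infty$ foliation that agrees with $\gamma$ near that set.

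\begin{lem}\label{l: closing}
Let $\fM$ be a compact saturated set of a $C^\infty$ foliation $\FF$ of positive codimension on a manifold $Y$. Then $\fM$ is diffeomorphic, as a foliated space, to a saturated set of a $C^\infty$ foliation of a closed manifold.
\end{lem}

\begin{proof}
Take a proper $C^\infty$ function $g:Y\to[0,\infty)$ that vanishes near $\fM$ and has $1$ as a regular value. Let
\[
Y'=\{\,(y,s)\in Y\times\R\mid g(y)+s^2=1\,\}\;,\qquad W=Y'\times S^1\;.
\]
Consider the foliation of $Y\times S^1$ with leaves $L\times\{*\}$, for leaves $L$ of $\FF$, and let $\gamma$ be its pull-back to $W$. Its normal bundle is the pull-back of $N\FF\oplus\R$. Choose a vector field transverse to $Y'$ in $Y\times\R$, equal to $\partial_s$ near $\fM\times\{1\}$. Sending the unit tangent vector of $S^1$ to this field identifies $TW$ with the pull-back of $TY\oplus\R$. The resulting epimorphism to $N\FF\oplus\R$ is the differential of $\gamma$ near $\fM\times\{1\}\times S^1$. So Thurston's theorem applies.
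\end{proof}

\section{Realization of colorings by smooth actions}\label{s: action}

\begin{thm}\label{t: action}
Let $\omega$ be a coloring of $\Z^D$ of exponent $\alpha<1$. There is a $C^\infty$ action $T$ of $\Z^D$ on some $\R^N$, with an orbit $p(z)=T^zp(0)$, such that the orbit closure $\Omega$ is compact and totally disconnected, the action on $\Omega$ is free, and $p(z)\mapsto\omega(z)$ extends to a locally constant function on $\Omega$.
\end{thm}

The pattern of $\omega$ around a large cube $U$ will be written as a block of binary digits in a coordinate of $p(z)$, for $z\in U$. Near the boundary of $U$, this block is so far from the binary point that it can be written or erased by a $C^\infty$ small perturbation. In the middle of $U$, it is close enough to the binary point to dictate the blocks of smaller cubes. We begin with the functions that shift the blocks.

\subsection{Heights}\label{ss: heights}

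Fix an integer $m\ge3$ with $\alpha<1-1/m$, and let $K=5m$. The following definitions will be used with both $\beta=1/m$ and $\beta=1-1/m$. Let
\[
P_k=2^{mk^2}\;,\qquad A_k=P_k^\beta\;,\qquad Q_k=P_k/A_k\;,\qquad E_k=A_{k-4}\;.
\]
These are powers of $2$, and $A_{k-1}=o(A_k)$. For $k\ge2$, $e\in\{0,\frac12\}$, $i\in\Z/K$ and $n\in\Z$, let
\begin{gather*}
\eta_{k,e}(n)=\max\big\{0,\ A_k/8-\dist\big(\lfloor n/Q_k+\tfrac12\rfloor,(\Z+e)A_k\big)\big\}\;,\\
h_{i,e}(n)=\sum_{k\ge2,\ k\equiv i}\big(\eta_{k,e}(n)-\eta_{k,e}(0)\big)\;.
\end{gather*}
The function $\eta_{k,e}$ is integer valued and $P_k$-periodic. It changes between $n-1$ and $n$ only if $n\equiv Q_k/2\pmod{Q_k}$, and then by at most $1$. These congruence classes are disjoint for different $k$. So the sum has finitely many nonzero terms, and its increments lie in $\{-1,0,1\}$.

\begin{lem}\label{l: heights}
The functions $h=h_{i,e}$ have the following properties:
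\begin{enumerate}[{\rm(i)}]
\item\label{i: Holder} $|h(n+t)-h(n)|\le4|t|^\beta$.
\item\label{i: own} If $k\equiv i$, the oscillation of $h-\eta_{k,e}$ on intervals of length $2P_k$ is $o(E_k)$.
\item\label{i: next} If $k+1\equiv i$, the oscillation of $h$ on intervals of length $2P_k$ is $o(A_k)$.
\item\label{i: poly} The coloring $n\mapsto h(n+1)-h(n)$ has polynomially many $R$-patterns.
\end{enumerate}
\end{lem}

\begin{proof}
On an interval of length $t$, the terms of index at most $k$ have total oscillation at most $A_k$. Those of index at least $k$ have total oscillation at most $2t/Q_k+1$, because they change only at multiples of $Q_k/2$.

For~\ref{i: Holder}, split the sum at the least $k\ge2$ with $P_k>|t|$. For~\ref{i: own}, we get the bound $A_{k-K}+4P_k/Q_{k+K}+1$, and $P_k/Q_{k+K}\le A_{k-5}$ by the choice of $K$. For~\ref{i: next}, we get $A_{k+1-K}+4A_kQ_k/Q_{k+1}+1$. For~\ref{i: poly}, the terms with $Q_k\le8R$ have a common period at most $(8R)^m$, and the sum of the other terms changes at most once in an interval of radius $R$.
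\end{proof}

\subsection{Coding}\label{ss: coding}

In this subsection, $\omega$ is any coloring of $\Z^D$ of exponent less than $\beta$. We consider \emph{levels} $k\ge k_0$, where $k_0$ is taken as large as needed.

A \emph{register of class $i\in\Z/K$} is a pair $a=(i,e)$ with $e\in\{0,\frac12\}^D$. Let $h_a(z)=\sum_jh_{i,e_j}(z_j)$ for $z\in\Z^D$. For $k\equiv i$, the \emph{$k$-cells of $a$} are the cubes
\[
U=o_U+V_k\;,\qquad V_k=\Z^D\cap[-P_k/2,P_k/2)^D\;,\qquad o_U\in P_k\big(\Z^D+e+(\tfrac12,\dots,\tfrac12)\big)\;.
\]
They form a partition of $\Z^D$. A point $z$ is \emph{central} in $U$ if $|z-o_U|\le P_k/4$. Every point is central in a $k$-cell of some register of class $k$.

For $|z-o_U|\le P_k$, define the \emph{depth} $\ell_U(z)=E_k+h_a(z)-h_a(o_U)$, which is an integer. By Lemma~\ref{l: heights}~\ref{i: own}, it equals $(1+o(1))E_k+\sum_j\eta_{k,e_j}(z_j)$. Hence
\begin{equation}\label{depth}
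\begin{cases}
E_k/2\le\ell_U(z)\le DA_k&\text{always,}\\
\ell_U(z)\le2E_k&\text{if $z$ is central in $U$,}\\
\ell_U(z)\ge A_k/8&\text{if $z$ is an end of a lattice edge that leaves $U$.}
\end{cases}
\end{equation}

The \emph{type} of a $k$-cell $U$ consists of the class of $o_U$ modulo $P_{k+1}$ and the $2P_k$-pattern of $\omega$ at $o_U$. There are at most $2^{E_k-1}$ types, because $E_k=P_k^{\beta-o(1)}$. So we can encode the types injectively by numbers $w_U\in[1,\frac32]\cap2^{-E_k}\Z$. Define
\[
y^k_a(z)=\sum_Uw_U\,2^{-\ell_U(z)}\;,
\]
where $U$ runs over the cells of $a$ that contain $z$ and have level at least $k$. Let $y^k=(y^k_a)_a$. If $z$ and $z'$ are joined by a lattice edge, then
\begin{equation}\label{recurrence}
\big|y^k_a(z')-2^{h_a(z)-h_a(z')}y^k_a(z)\big|\le4\cdot2^{-A_k/8}\;.
\end{equation}
Indeed, the terms of the cells containing both points cancel, and the other terms are bounded by~\eqref{depth}.

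For $k$ in the class of $a$, the values of $y^{k_0}_a$ are covered by $2^{O(E_k)}$ intervals of length $2^{1-E_{k+K}/2}$. So the image of $y^{k_0}$ has compact and totally disconnected closure.

\begin{lem}\label{l: decoding}
Let $k_0\le l\le k$. Suppose that $z\equiv z'\pmod{P_k}$, and that $|y^l_a(z)-y^l_a(z')|\le2^{-4E_k}$ for all registers $a$ of class $k$. Then $z\equiv z'\pmod{P_{k+1}}$, and $\omega$ has the same $P_k$-pattern at $z$ and $z'$.
\end{lem}

\begin{proof}
Choose $a$ so that $z$ is central in a $k$-cell $U$ of $a$, and let $U'=U+z'-z$. Let $j$ be the first level at which the terms of $y_a^l(z)$ and $y_a^l(z')$ differ, and suppose that $j\le k$. Write these terms as $w2^{-\ell}$ and $w'2^{-\ell'}$. Since $w,w'\in[1,\frac32]\cap2^{-E_j}\Z$, they differ by at least $2^{-\ell-E_j}$. The later terms add up to at most $2^{1-E_{j+K}/2}$, which is less than half of that, because $\ell\le DA_j=o(E_{j+K})$. Thus $|y^l_a(z)-y^l_a(z')|\ge2^{-\ell-E_j-1}$.

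But $\ell+E_j\le3E_k$ if $j=k$, and $\ell+E_j\le(D+1)A_{k-K}\le3E_k$ if $j<k$. This contradicts the hypothesis. So the terms of level $k$ agree, and therefore $w_U=w_{U'}$. Hence $U$ and $U'$ have the same type, which gives both conclusions.
\end{proof}

\subsection{A diffeomorphism that generates the heights}\label{ss: base}

Let $\omega_1$ be the coloring of $\Z$ that records $h_{i,e}(n+1)-h_{i,e}(n)$ for all $i$ and $e$, and for both values of $\beta$.

\begin{prop}\label{p: base}
There is a $C^\infty$ diffeomorphism $S$ of some $\R^{N_1}$, with an orbit $(s_n)$ whose closure is compact and totally disconnected, such that $|DS^t(s_n)|\le\exp(C|t|^{1/m})$ and, for large $k$,
\begin{equation}\label{base}
|s_n-s_{n'}|\le2^{-4P_k^{1/m}}\ \Longrightarrow\ n\equiv n'\pmod{P_k}\quad\text{and}\quad\omega_1(n)=\omega_1(n')\;.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{l: heights}~\ref{i: poly}, Section~\ref{ss: coding} applies to $\omega_1$ with $D=1$ and $\beta=1/m$. Let $x_n=(\bar n,y^{k_0}(n))$, where $\bar n$ is the remainder of $n$ modulo $P_{k_0}$. Let $L_n$ be the diagonal matrix with entries $1$ and $2^{h_a(n)-h_a(n+1)}$.

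Suppose that $|x_n-x_{n'}|\le2^{-4E_k}$. Then $\bar n=\bar n'$. Applying Lemma~\ref{l: decoding} successively at the levels $k_0,\dots,k$, we get that $n\equiv n'\pmod{P_{k+1}}$, and that $\omega_1$ has the same $P_k$-pattern at $n$ and $n'$. So $L_n=L_{n'}$. Moreover the terms of level less than $k$ in $x_{n+t}$ and $x_{n'+t}$ agree for $|t|\le1$, since their types and depths are determined by these data. Then~\eqref{recurrence} gives
\[
|x_{n'+1}-x_{n+1}-L_n(x_{n'}-x_n)|\le8\cdot2^{-A_k/8}\;.
\]
If $n\ne n'$, there is a largest such $k$, and for it $|x_n-x_{n'}|>2^{-4A_{k-3}}$. So the left-hand side is $O(|x_n-x_{n'}|^r)$ for every $r$. By Whitney's theorem, there is a $C^\infty$ map $f$ with $f(x_n)=x_{n+1}$ and $Df(x_n)=L_n$. In the same way, there is a $C^\infty$ map $f'$ with $f'(x_{n+1})=x_n$ and $Df'(x_{n+1})=L_n^{-1}$.

The map
\[
S(x,x')=\big(f(x)+x',\ x-f'(f(x)+x')\big)
\]
is a diffeomorphism, being a composite of two shears and a swap. The points $s_n=(x_n,0)$ form an orbit that satisfies~\eqref{base}, and
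\[
DS(s_n)=\begin{pmatrix}L_n&I\\0&-L_n^{-1}\end{pmatrix}\;.
\]
The bound on $DS^t(s_n)$ now follows from Lemma~\ref{l: heights}~\ref{i: Holder}.
\end{proof}

\subsection{The action}\label{ss: action}

For $D\ge2$, Whitney's theorem would not produce commuting maps, so we use conjugations instead.

\begin{proof}[Proof of Theorem~\ref{t: action}]
Apply Section~\ref{ss: coding} to $\omega$ with $\beta=1-1/m$. The heights do not depend on $k_0$, so $k_0$ can be chosen after $S$. Note that $P_{k+1}^{1/m}=o(E_k)$.

By~\eqref{base}, there are $C^\infty$ functions $c_{i,e}$ on $\R^{N_1}$ that equal $h_{i,e}(n+1)-h_{i,e}(n)$ on a ball of fixed radius around every $s_n$. Let $\R^N$ be the space of pairs $(s,y)$, where $s=(s^1,\dots,s^D)\in(\R^{N_1})^D$, and $y=(y_a)$ has a real coordinate for every register. Define an action $G$ of $\Z^D$ on $\R^N$ as follows: the $j$th generator applies $S$ to $s^j$, and multiplies $y_{(i,e)}$ by $2^{-c_{i,e_j}(s^j)}$. These generators commute. Write
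\[
G^v(s,y)=\big(S^vs,(\lambda_a(v,s)\,y_a)_a\big)\;,\qquad s(z)=(s_{z_1},\dots,s_{z_D})\;,\qquad p^k(z)=(s(z),y^k(z))\;.
\]
Every $\lambda_a$ is a multiplicative cocycle, and $\lambda_a(v,s(z))=2^{h_a(z)-h_a(z+v)}$. Below, $u$ denotes a standard generator of $\Z^D$ or its inverse.

\begin{claim}\label{cl: H_k}
There are diffeomorphisms $H_k$ of $\R^N$ ($k\ge k_0$) such that $H_kp^{k+1}(z)=p^k(z)$ for all $z$, the maximal displacements of the maps $H_k$ have a finite sum, and, for every fixed $r$,
\[
[H_k^{\pm1}]_r\le2^{o(A_k)}\;,\qquad\|H_kG^uH_k^{-1}-G^u\|_r\le2^{-A_k/8+o(A_k)}\;.
\]
\end{claim}

Let $\pi$ be the projection that keeps only $s$ and the registers of class $k+1$. The action $G$ descends to its image. Let $q(z)=\pi p^{k+1}(z)$ and $\sigma=2^{-4E_{k+1}}$. If $|q(z)-q(z')|\le\sigma$, then $z\equiv z'\pmod{P_{k+1}}$ by~\eqref{base}, and $\omega$ has the same $P_{k+1}$-pattern at $z$ and $z'$ by Lemma~\ref{l: decoding}.

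Fix a register $a$ of class $k$. Let $\chi(z)=w_U2^{-E_k}$ if $z=o_U$ for a $k$-cell $U$ of $a$, and let $\chi(z)=0$ otherwise. We have just seen that $\chi(z)=\chi(z')$ if $|q(z)-q(z')|\le\sigma$. So there is a function equal to $\chi(z)$ on the ball of radius $\sigma/4$ around every $q(z)$, and equal to zero elsewhere. Mollifying it, we get a $C^\infty$ function $g$ that equals $\chi(z)$ within distance $\sigma/8$ of $q(z)$, is supported within distance $\sigma/2$ of the points $q(o_U)$, and satisfies $\|g\|_r\le C_r2^{-E_k}\sigma^{-r}$. Define
\[
F_{a,v}=\big(\lambda_a(v,\cdot)\,g\big)\circ G^{-v}\quad(|v|\le P_k)\;,\qquad F_a=\sum_{v\in V_k}F_{a,v}\;.
\]
Let $H_k$ add $F_a\circ\pi$ to $y_a$, for every register $a$ of class $k$. Since $\pi$ ignores these registers, $H_k$ is a diffeomorphism, whose inverse subtracts the same functions.

Applying~\eqref{recurrence} along a lattice path, and using Lemma~\ref{l: heights}~\ref{i: next}, we get, for $v\in V_k$,
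\[
|G^{-v}q(z)-q(z-v)|\le2^{o(A_k)-A_{k+1}/8}<\sigma/8\;.
\]
Hence $F_{a,v}(q(z))=2^{h_a(z-v)-h_a(z)}\chi(z-v)$. It follows that $F_a(q(z))=w_U2^{-\ell_U(z)}$, where $U$ is the $k$-cell of $a$ containing $z$. This means that $H_kp^{k+1}(z)=p^k(z)$.

Next we estimate $F_{a,v}$. If $s$ is within distance $\sigma$ of $s(o_U)$ and $|v|\le P_k$, then $S^vs$ is within distance $\sigma^{1/2}$ of $s(o_U+v)$ by Lemma~\ref{l: derivatives}. So every cocycle $\lambda_{a'}(v,\cdot)$ takes the same value at $s$ and $s(o_U)$. Near the support of $F_{a,v}$, the map $G^{-v}$ is therefore locally the product of $S^{-v}$ and a constant diagonal matrix. The first factor is controlled by Lemma~\ref{l: derivatives}, and the entries of the second one are $2^{o(A_k)}$ by Lemma~\ref{l: heights}~\ref{i: next}. Since also $\sigma^{-r}=2^{o(A_k)}$, we obtain
\begin{equation}\label{F_av}
\|F_{a,v}\|_0\le2^{1-E_k/2}\;,\qquad\|F_{a,v}\|_r\le2^{o(A_k)}\sup_U2^{-\ell_U(o_U+v)}\;.
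\end{equation}
This gives the bounds on the displacement of $H_k$ and on $[H_k^{\pm1}]_r$.

Finally, the only nonzero components of $H_kG^uH_k^{-1}-G^u$ are given by the functions $F_a\circ G^u-\lambda_a(u,\cdot)F_a$. The cocycle identity gives $\lambda_a(u,\cdot)F_{a,v}=F_{a,v+u}\circ G^u$. So all terms cancel, except the terms $\pm F_{a,v}\circ G^u$ with $v$ in the symmetric difference of $V_k$ and $V_k+u$. For these, $\ell_U(o_U+v)\ge A_k/8$ by~\eqref{depth}, and the derivatives of $G^u$ are uniformly bounded on their supports. Thus Claim~\ref{cl: H_k} follows from~\eqref{F_av}.

Let $J_k=H_{k_0}\cdots H_k$, and consider the actions $T_k=J_kGJ_k^{-1}$. The maps $J_k$ have uniformly bounded displacement, and $[J_k^{\pm1}]_r\le2^{O(A_k)}$ by~\eqref{chain rule}. Since
\[
T_k^u=J_{k-1}\,(H_kG^uH_k^{-1})\,J_{k-1}^{-1}\;,
\]
we have $\|T_k^u-T_{k-1}^u\|_r\le2^{-A_k/8+o(A_k)}$ on every bounded set. So the maps $T_k^u$ converge, with all their derivatives, on bounded sets. Their limits satisfy the relations of $\Z^D$, and define a $C^\infty$ action $T$.

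Let $p(z)=p^{k_0}(z)=J_kp^{k+1}(z)$. By~\eqref{recurrence},
\[
|T_k^up(z)-p(z+u)|=|J_kG^up^{k+1}(z)-J_kp^{k+1}(z+u)|\le2^{O(A_k)-A_{k+1}/8}\to0\;.
\]
Thus $p(z)=T^zp(0)$. We already know that $\Omega$ is compact and totally disconnected. By~\eqref{base} and Lemma~\ref{l: decoding}, $\omega(z)=\omega(z')$ whenever $|p(z)-p(z')|\le2^{-4E_{k_0}}$, which gives the locally constant extension. By~\eqref{base}, the map $p(z)\mapsto z\bmod P_k$ also extends continuously to $\Omega$, for every $k$. These extensions are equivariant, so the action on $\Omega$ is free.
\end{proof}

\section{Embedding graphs with few patterns}\label{s: embedding}

\begin{prop}\label{p: embedding}
Let $X$ be a labeled graph of polynomial growth and exponent $\alpha$, and let $0<\delta<1/10$. There are a map $F:X\to\Z^{D_0}$, for some $D_0$, and a map $\nu$ from $X$ to a finite set such that:
\begin{enumerate}[{\rm(a)}]
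\item\label{i: Lipschitz} $|F(x)-F(y)|\le2$ if $x$ and $y$ are adjacent;
\item\label{i: compression} $|F(x)-F(y)|\ge d(x,y)^{1-3\delta}$ if $d(x,y)$ is large enough;
\item\label{i: colors} $|F(x)-F(y)|>4$ if $x\ne y$ and $\nu(x)=\nu(y)$; and
\item\label{i: exponent} with the additional labels $\nu(x)$ on vertices and $F(y)-F(x)$ on edges, $X$ has exponent $(1+2\delta)\alpha$.
\end{enumerate}
\end{prop}

Arbitrary choices at a small scale would create too many patterns. So the choices at every scale will be deduced, by a local rule, from those at the next larger scale.

Fix $b$ and $\delta$, and let $\theta=\delta^2/100$. An \emph{$r$-naming} of a graph satisfying~\eqref{growth} is a function with positive integer values at most $r^{9b}$ that separates any two vertices at distance at most $r^{1+\delta/2}$. For large $r$, one exists by the greedy algorithm.

\begin{lem}\label{l: marks}
For every $\Lambda\ge100$, there is an integer $c$ such that the following holds for large $r$. There is a rule of radius $3r^{1+\delta/2}$ that, applied to any labeled graph satisfying~\eqref{growth} and equipped with an $r^{1+\delta}$-naming, produces a family of \emph{marks}. Every mark $\mu$ has a center $u_\mu$, a radius $\rho_\mu\le r^{1+\theta}$ of the form $(10\Lambda)^ir$ with $i\ge0$, a color in $\{1,\dots,c\}$, and a name, which is a positive integer at most $r^{7b}$. Moreover:
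\begin{enumerate}[{\rm(i)}]
\item\label{i: cover} the balls $B(u_\mu,\rho_\mu)$ cover the graph;
\item\label{i: separated} different marks with the same color and the same radius $\rho$ have centers at distance greater than $\Lambda\rho$; and
\item\label{i: names} different marks with centers at distance at most $3r^{1+\delta/2}$ have different names.
\end{enumerate}
In particular, for every vertex $x$, only $O(\log r)$ marks satisfy $d(x,u_\mu)\le\Lambda\rho_\mu/2$.
\end{lem}

\begin{proof}
Let $\nu$ be the given naming, and let $\eta=\theta^2/(10b)$. The number $I$ of allowed radii is at least $\theta\log r/\log(10\Lambda)$. A vertex $x$ is called \emph{good} for an allowed radius $\rho$ if
\[
|B(x,3\Lambda\rho)|\le(c-1)\,|B(x,\rho/2)|\;,\qquad|B(x,r^\eta\rho)|\le r^\theta\,|B(x,\rho/2)|\;.
\]
All of these balls have at most $r^{2b}$ vertices. The intervals $[\rho/2,3\Lambda\rho]$ are disjoint, so the first inequality fails for at most $2b\log r/\log(c-1)$ radii, which is at most $I/3$ if $c$ is large. The intervals $[\rho/2,r^\eta\rho]$ overlap with multiplicity at most $\eta\log r/\log(10\Lambda)+2$. The second inequality fails for at most $2b/\theta$ times that many radii, which is at most $I/3$ if $r$ is large. So every vertex is good for some radius.

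Fix $\rho$, and let $Y$ be a set of good vertices at mutual distances greater than $\rho$. The balls $B(y,\rho/2)$, $y\in Y$, are disjoint. Using the goodness of the center of the smallest one, we get
\begin{equation}\label{packing}
|Y\cap B(x,\Lambda\rho)|\le c-1\;,\qquad|Y\cap B(x,r^\eta\rho/3)|\le r^\theta\qquad\text{for all $x$}\;.
\end{equation}

\begin{claim}\label{cl: sieve}
A rule of radius $O(r^\theta\rho\log r)$ selects, in any set $Z$ of good vertices, a maximal subset with mutual distances greater than $\Lambda\rho$.
\end{claim}

The values of $\nu$ have $l=O(\log r)$ binary digits. For $j=1,\dots,l$ in turn, delete every remaining point with $j$th digit $1$ that is within distance $\Lambda\rho$ of a remaining point with $j$th digit $0$. (This is the ruling set algorithm of \cite{AGLP}.) The survivors have mutual distances greater than $\Lambda\rho$, and every point of $Z$ is within distance $l\Lambda\rho\le r^\eta\rho/3$ of a survivor. Select the survivors, remove their closed $\Lambda\rho$-neighborhood from $Z$, and repeat the procedure with the rest of $Z$. A point that is left after $j$ repetitions has $j$ selected points within distance $r^\eta\rho/3$. So $j\le r^\theta$ by~\eqref{packing}, which proves Claim~\ref{cl: sieve}.

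For $a=1,\dots,c$ in turn, apply Claim~\ref{cl: sieve} to the set of good vertices at distance greater than $\rho$ from all centers of radius $\rho$ chosen so far. The selected points are the centers of the marks of radius $\rho$ and color $a$. Then~\ref{i: separated} holds. A good vertex at distance greater than $\rho$ from all of these centers would be within distance $\Lambda\rho$ of a center of every color, contradicting~\eqref{packing}. This gives~\ref{i: cover}. So far, the rule has radius $O(r^{1+2\theta}\log r)$.

For a center $u$, let $p$ be the least prime that divides no difference $\nu(u)-\nu(v)$ with $0<d(u,v)\le3r^{1+\delta/2}$. These differences have at most $r^{2b}$ prime factors altogether, so $p\le r^{3b}$. The name of a mark centered at $u$ encodes $p$, the residue of $\nu(u)$ modulo $p$, the radius and the color. Then~\ref{i: names} holds. The last assertion follows from~\ref{i: separated}.
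\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: embedding}]
Let $r_0$ be large, and let $r_{k+1}=r_k^{1+\delta}$. Fix a top level $l$, take any $r_l$-naming $\nu_l$, and let $G_l=0$. We define $r_k$-namings $\nu_k$ and maps $G_k:X\to\R^{D_0}$ by descending induction on $k<l$. Write $r=r_k$, and apply Lemma~\ref{l: marks} to $\nu_{k+1}$ with $\Lambda=100$.

Among the marks with $x\in B(u_\mu,\rho_\mu)$, take the one of least name. Let $\nu_k(x)$ encode this name and the rank of $x$ as seen from $u_\mu$. This is an $r$-naming by Lemma~\ref{l: marks}~\ref{i: names}.

Let $\phi_\mu(x)=\max\{0,\min\{1,2-d(x,u_\mu)/\rho_\mu\}\}$, and define
\[
\Pi_kg=\sum_\mu\phi_\mu\,g(u_\mu)\Big/\sum_\mu\phi_\mu
\]
for vector valued functions $g$ on $X$. The denominator is at least $1$, every $\phi_\mu$ is $1/r$-Lipschitz, and only $O(\log r)$ of them are nonzero at any point. Hence, for the sup norm,
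\begin{equation}\label{Pi}
\|\Pi_kg\|\le\|g\|\;,\qquad\|\Pi_kg-g\|\le2r^{1+\theta}\Lip g\;,\qquad\Lip\Pi_kg\le r^{2\theta}\Lip g\;.
\end{equation}

Link two marks of the same color when their balls $B(u_\mu,3\rho_\mu)$ meet, and call the resulting components \emph{clusters}. Every cluster has a unique mark $\mu$ of largest radius, its \emph{leader}, and all of its balls lie in $B(u_\mu,4\rho_\mu)$. This follows by induction on the radius $\rho$: the clusters formed by smaller marks have diameter at most $\rho$, so they cannot link two marks of radius $\rho$, by Lemma~\ref{l: marks}~\ref{i: separated}.

Write the value of $\nu_{k+1}$ at the center of the leader in base $\lceil r^\theta\rceil$, with $s=\lceil10b/\theta\rceil$ digits. Assign to the cluster the vector $v\in[0,1]^{1+s}$ whose first entry is $1$, and whose other entries are these digits divided by $\lceil r^\theta\rceil$. For a color $a$, let
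\[
f_{k,a}(x)=r^{1-\delta}\max_\mu\phi_\mu(x)\cdot v\;,
\]
where $\mu$ runs over the marks of color $a$, and $v$ is the vector of the cluster containing those with $\phi_\mu(x)>0$; if there are none, let $f_{k,a}(x)=0$. Fix an integer $J$ with $(1+\delta)^J\ge4/\delta$, and let $\R^{D_0}$ be the sum of $J$ copies of $\R^{c(1+s)}$. Let $f_k=(f_{k,a})_a$, placed in the copy of index $k\bmod J$. Then $\|f_k\|\le r^{1-\delta}$ and $\Lip f_k\le r^{-\delta}$. Moreover
\begin{equation}\label{f_k}
10r_k^{1+\theta}\le d(x,y)\le10r_{k+1}^{1+\theta}\ \Longrightarrow\ |f_k(x)-f_k(y)|\ge r_k^{1-\delta-\theta}/4\;.
\end{equation}
Indeed, $f_{k,a}(x)=r^{1-\delta}v$ for some $a$. Either $f_{k,a}(y)=0$, or $f_{k,a}(y)=r^{1-\delta}tv'$ with $0<t\le1$. In the second case, the centers of the two leaders are different and are separated by $\nu_{k+1}$, so $|v-v'|\ge1/\lceil r^\theta\rceil$. Then $|v-tv'|\ge\max\{1-t,|v-v'|-(1-t)\}\ge|v-v'|/2$.

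The inductive step is completed by setting
\[
G_k=\Pi_k\widehat G_{k+1}+f_k\;,
\]
where $\widehat G_{k+1}$ is $G_{k+1}$ rounded down to $2^{-k-2}\Z^{D_0}$. Finally, let $F=\lfloor G_0\rfloor$ and $\nu=\nu_0$.

Up to an error at most $1/2$, we have $G_k=\sum_{j\ge k}\Pi_k\cdots\Pi_{j-1}f_j$. Since $\prod_{i<j}r_i^{2\theta}\le r_j^{2\theta/\delta}=r_j^{\delta/50}$, the $j$th term is $r_j^{-49\delta/50}$-Lipschitz by~\eqref{Pi}. So
\begin{equation}\label{G_k}
|G_k(x)-G_k(y)|\le d(x,y)+1\;,
\end{equation}
which gives~\ref{i: Lipschitz}. For $g_j=\Pi_0\cdots\Pi_{j-1}f_j$, we also get from~\eqref{Pi} and the choice of $J$ that
\[
\|g_k-f_k\|\le r_k^{1-3\delta/2}\;,\qquad\sum_{j<k}\|g_j\|\le r_k^{1-3\delta/2}\;,\qquad10r_{k+1}^{1+\theta}\sum_{j\ge k+J}\Lip g_j\le1\;.
\]
Let $k<l$, and let $x$ and $y$ be as in~\eqref{f_k}. Looking at the copy of index $k\bmod J$, we obtain
\[
|F(x)-F(y)|\ge r_k^{1-\delta-\theta}/4-4r_k^{1-3\delta/2}-3\ge d(x,y)^{1-3\delta}\;.
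\]
This gives~\ref{i: compression} for $10r_0^{1+\theta}\le d(x,y)\le r_l$. It also gives~\ref{i: colors} for $d(x,y)\le r_l$, because $\nu$ is an $r_0$-naming.

It remains to count patterns. The \emph{$k$-view} from $x$ is the $r_k$-pattern of $X$ at $x$, with the additional labels $\nu_k$ and $G_k-\lfloor G_k(x)\rfloor$. For $k<l$, it is determined by the $10r_k^{1+\theta}$-pattern of $X$ at $x$, together with the following data for every mark with $d(x,u_\mu)\le3\rho_\mu$: its center, radius, color and name, the vector of its cluster, and $\widehat G_{k+1}(u_\mu)-\lfloor G_k(x)\rfloor$. There are $O(\log r_k)$ such marks, and the data of each one take $r_k^{O(1)}$ values, by~\eqref{G_k}. So the number of $k$-views is at most
\[
p_X(10r_k^{1+\theta})\,\exp\big(O(\log^2r_k)\big)\;.
\]

On the other hand, $(\nu_j,G_j)$ is obtained from $(\nu_{j+1},G_{j+1})$ by a rule of radius $4r_j^{1+\delta/2}$, which commutes with the addition of constant integer vectors. The sum of these radii for $j<k$ is at most $r_k/2$. So the $k$-view from $x$ determines the $R$-pattern of the labeled graph in~\ref{i: exponent} at $x$, for $R\le r_k/2$. The least $k$ with this property has $r_k\le\max\{r_0,(2R)^{1+\delta}\}$. Hence there are at most $\exp(CR^{(1+2\delta)\alpha})$ such patterns for $R\le r_{l-1}/2$, where $C$ is independent of $l$.

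Normalize $F$ to vanish at a fixed vertex, and take a pointwise limit of $(F,\nu)$ along a subsequence as $l\to\infty$. The limit satisfies~\ref{i: Lipschitz}--\ref{i: exponent}.
\end{proof}

\section{Realization of manifolds as leaves}\label{s: realization}

\begin{proof}[Proof of Theorem~\ref{t: main}]
Take an atlas of finite type $(\xi_x)_{x\in X}$ of exponent $\alpha<1$. Apply Proposition~\ref{p: embedding} with $\delta$ so small that $\alpha'=(1+2\delta)\alpha/(1-3\delta)<1$. Let $\psi\ge0$ be a compactly supported $C^\infty$ function on $B_3$, equal to $1$ on $B_2$, and let $\psi_x=\psi\circ\xi_x^{-1}$, extended by zero. Define $\Phi:M\to\R^D$ by
\begin{equation}\label{Phi}
\Phi=\bigg(\frac{\sum_x\psi_x\,F(x)}{\sum_x\psi_x},\ \Big(\sum_{\nu(x)=a}\psi_x\cdot(1,\xi_x^{-1})\Big)_a\bigg)\;,
\end{equation}
where $a$ runs over the values of $\nu$. On $\xi_x(B_3)$, the first component is within distance $2$ of $F(x)$. The other components are bounded, and each of their sums has at most one nonzero term at any point.

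\begin{claim}\label{cl: Phi}
$\Phi$ is a quasi-isometry onto a properly embedded submanifold $E\subset\R^D$, and $\omega(z)=(E-z)\cap(-1,1)^D$ is a coloring of $\Z^D$ of exponent $\alpha'$.
\end{claim}

There are finitely many maps $\Phi\xi_x-(F(x),0)$, and they are immersions on $\overline{B_1}$. So $\Phi$ distorts lengths by a bounded factor. It is proper by Proposition~\ref{p: embedding}~\ref{i: compression}. Suppose that $\Phi(y)=\Phi(y')$ with $y\in\xi_x(B_1)$. Then $y'=\xi_{x'}\xi_x^{-1}(y)$ for some $x'$ with $\nu(x')=\nu(x)$, and $|F(x)-F(x')|\le4$. So $x=x'$ by Proposition~\ref{p: embedding}~\ref{i: colors}, and $y=y'$.

Now suppose that $E$ meets the cube of center $z$ and radius $R+1$, at a point of $\Phi\xi_x(B_3)$. By Proposition~\ref{p: embedding}~\ref{i: compression}, all charts whose images meet this cube are within distance $O(R^{1/(1-3\delta)})$ of $x$. So the $R$-pattern of $\omega$ at $z$ is determined by $z-(F(x),0)$, which takes $O(R^D)$ values, and by a pattern of radius $O(R^{1/(1-3\delta)})$ of the labeled graph in Proposition~\ref{p: embedding}~\ref{i: exponent}. This proves Claim~\ref{cl: Phi}.

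Apply Theorem~\ref{t: action} to $\omega$. Let $\Sigma$ be the suspension of $T$, which is the quotient of $\R^N\times\R^D$ by the relations $(p,v)\sim(T^zp,v-z)$. The group $\R^D$ acts on $\Sigma$ by translations of the second factor. It acts freely on the image $\widehat\Omega$ of $\Omega\times\R^D$, which is compact.

For every value $e\subset(-1,1)^D$ of $\omega$, let $\Omega_e$ be the corresponding clopen subset of $\Omega$. Choose open neighborhoods $O_e$ of $\Omega_e$ in $\R^N$ so small that, for $|z|\le1$, the set $T^zO_e$ meets $O_{e'}$ only if $T^z\Omega_e$ meets $\Omega_{e'}$. In that case, there is some $w\in\Z^D$ with $\omega(w)=e$ and $\omega(w+z)=e'$. Hence, for $v,v-z\in(-1,1)^D$,
\[
v\in e\iff v+w\in E\iff v-z\in e'\;.
\]

Let $O\subset\Sigma$ be the image of $\bigcup_eO_e\times(-1,1)^D$, which is an open neighborhood of $\widehat\Omega$. The above equivalence shows that the images of the sets $O_e\times e$ fit together into a submanifold $Y$, closed in $O$. The slices $\{*\}\times e$ define a $C^\infty$ foliation of $Y$, whose leaves are the components of its intersections with the orbits of $\R^D$. The set $Y\cap\widehat\Omega$ is compact and saturated, and its transversals are totally disconnected. Its leaves have no holonomy, because they lie in simply connected orbits.

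The image of $(p(0),v)$ belongs to $Y$ just when $v\in E$. So $E$ is a leaf in $Y\cap\widehat\Omega$. Its Euclidean metric is the restriction of a continuous leafwise metric, and therefore it is quasi-isometric to the metric induced by any ambient one. Applying Lemma~\ref{l: closing} to the closure $\fM$ of this leaf, we get the required foliation.

Finally, suppose that $X$ is repetitive, and take a leaf $L$ in a minimal subset $\fM'\subset\fM$. It is a component of a limit of translates of $E$. So it is the image, by~\eqref{Phi}, of the manifold glued from a pointed limit $X'$ of $X$ with its additional labels. By repetitivity, every pattern of $X$ with its original labels occurs in $X'$. Taking a further limit in $\overline L=\fM'$, we get a leaf glued from a graph that is isomorphic to $X$ with its original labels. This leaf is quasi-isometric to $M$, and its closure is $\fM'$.
\end{proof}

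\section{The complexity of leaves}\label{s: converse}

Following Attie and Hurder \cite{AH}, a ball of radius $R$ in a leaf is approximately determined by $O(R)$ digits of a transverse coordinate. To obtain an atlas with few exact patterns, we must round these coordinates in a coherent way. This will be done with Lemma~\ref{l: marks}.

\begin{proof}[Proof of Theorem~\ref{t: converse}]
We can assume that $M$ is a leaf of a foliation of codimension $q$ on a closed Riemannian manifold $W$. Let $B'_s$ denote the open ball of center $0$ and radius $s$ in $\R^q$. Take a finite regular foliated atlas $\varphi_i:U_i\to B_6\times B'_6$ such that the sets $\varphi_i^{-1}(B_{1/2}\times B'_1)$ cover $W$. Regularity means that the charts extend beyond $\overline{U_i}$, and that a plaque of $U_i$ meets at most one plaque of $U_j$. Let $h_{ij}$ be the holonomy transformation from the chart $i$ to the chart $j$.

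Every plaque $x$ in $M$ has an index $i(x)$ and a transverse coordinate $t(x)$. These plaques form a graph $\XX$, labeled by indices, where adjacency means intersection. It satisfies~\eqref{growth} for some $b$, and so do its connected subgraphs.

Let $K_{ij}$ be the compact set of transverse coordinates, in the chart $i$, of the points of
\[
\varphi_i^{-1}(\overline{B_4}\times\overline{B'_4})\cap\varphi_j^{-1}(\overline{B_4}\times\overline{B'_4})\;.
\]
Choose $0<\tau<1$ so that $h_{ij}$ is defined on the closed $4\tau$-neighborhood of $K_{ij}$. An edge $(x,y)$ of $\XX$ is called \emph{solid} if $t(x)\in K_{i(x)i(y)}$; this is a symmetric condition.

A \emph{chain} of length $l\ge1$ is a sequence of indices $(i_0,\dots,i_l)$. It is \emph{$\sigma$-admissible for $t_0\in\R^q$} if the points $t_s=h_{i_{s-1}i_s}(t_{s-1})$ are defined, $|t_s|\le\sigma$ for $s\ge1$, and, at every step between indices $i\le j$, in either direction, the point in the chart $i$ is within distance $\sigma\tau$ of $K_{ij}$. We will use three facts, for some constant $C_1>1$:
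\begin{enumerate}[(A)]
\item\label{i: stable} Let $\sigma\le3$ and $0<\epsilon\le1$. If a chain of length $l$ is $\sigma$-admissible for $t_0$, and $|t_0-t'_0|\le\epsilon C_1^{-l}$, then it is $(\sigma+\epsilon)$-admissible for $t'_0$, and $|t_l-t'_l|\le\epsilon$.
\item\label{i: solid} Let $\rho\ge1$. Two plaques with $|t|\le3$ at distance at most $\rho$ in $\XX$ are joined by a path of at most $C_1\rho$ solid edges, whose intermediate plaques have $|t|\le1$.
\item\label{i: Reeb} Suppose that a chain of length $l$ is $3$-admissible for $t(x)$, and defines a closed path at $x$. Then it defines a closed path at every plaque $x'$ of the same index with $|t(x)-t(x')|\le C_1^{-l}$.
\end{enumerate}
Fact~\ref{i: stable} holds because the maps $h_{ij}$ are Lipschitz on compact sets. For~\ref{i: solid}, join the centers of the plaques by a curve of length $O(\rho)$, and subdivide it using a Lebesgue number of the cover by the sets $\varphi_i^{-1}(B_{1/2}\times B'_1)$. For~\ref{i: Reeb}, note that a leafwise loop of length $O(l)$ lifts along normal disks to all leaves that pass within distance $e^{-O(l)}$ of its base point. The end of the lift does not change when the loop is deformed through based loops of length $O(l)$. By the linear filling length, such a deformation contracts the loop, so the lifts are closed.

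Fix $0<\delta<1/10$. Let $\theta$ and $r_k$ be as in Section~\ref{s: embedding}, and let $\sigma_k=2-2^{-k-1}$ and $\epsilon_k=e^{-r_k}$. A \emph{$k$-reading} is a subgraph $\Gamma_k\subset\XX$, with a function $\hat t_k$ on its vertices, such that:
\begin{itemize}
\item $|\hat t_k-t|\le\epsilon_k$;
\item $\Gamma_k$ contains all plaques with $|t|\le\sigma_k-\epsilon_k$, and only plaques with $|t|\le\sigma_k+\epsilon_k$; and
\item two vertices $x$ and $y$ that are adjacent in $\XX$, with $i(x)<i(y)$, are adjacent in $\Gamma_k$ just when $\dist(\hat t_k(x),K_{i(x)i(y)})\le\sigma_k\tau$.
\end{itemize}
Take $r_0$ so large that $\epsilon_k+\epsilon_{k+1}\le\tau(\sigma_{k+1}-\sigma_k)$ for all $k$. Then $\Gamma_k$ contains every solid edge between its vertices. By~\ref{i: solid}, it is connected, and its distances are at most $C_1$ times those of $\XX$. Moreover $\Gamma_k\subset\Gamma_{k+1}$ for any readings. If $x\in\Gamma_{k+1}$, then any chain that is $(\sigma_k+\epsilon_k)$-admissible for $t(x)$ defines a path from $x$ in $\Gamma_{k+1}$.

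\begin{claim}\label{cl: reading}
If $r_0$ is large, there is a $0$-reading such that $\hat t_0$ takes finitely many values, and $\Gamma_0$ has exponent $1+2\delta$ with the additional labels $\hat t_0$.
\end{claim}

Start at a top level $l$ with the reading defined by $|t|\le\sigma_l$ and $\hat t_l=t$, and with any $r_l$-naming $\nu_l$. Given $(\Gamma_{k+1},\hat t_{k+1},\nu_{k+1})$, apply Lemma~\ref{l: marks} to $\Gamma_{k+1}$ with $r=r_k$ and $\Lambda=100C_1$. The \emph{seed} of a mark $\mu$ is $\hat t_{k+1}(u_\mu)$ rounded to the lattice of mesh $\exp(-r^{1+2\theta})$. Consider the chains from $u_\mu$, of length at most $C_1\rho_\mu$, that are $\sigma_k$-admissible for the seed. By~\ref{i: stable}, they define paths in $\Gamma_{k+1}$. Their ends form the \emph{territory} of $\mu$, which is ordered by using the first chain that leads to every plaque.

The vertex set of $\Gamma_k$ is the union of the territories. For a vertex $x$, take the mark of least name whose territory contains $x$. Let $\hat t_k(x)$ be the image of its seed along the first chain that leads to $x$. Let $\nu_k(x)$ encode its name and the rank of $x$ in its territory. By~\ref{i: stable},~\ref{i: solid} and Lemma~\ref{l: marks}, this defines a $k$-reading with an $r_k$-naming. It is obtained by a rule of radius $4r^{1+\delta/2}$ on $\Gamma_{k+1}$.

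Let us count the $r$-patterns of $(\Gamma_k,\hat t_k,\nu_k)$. The \emph{record} of a vertex $x$ consists of $i(x)$, the rounding of $t(x)$ to the above lattice, and the following data for every mark whose center is within distance $\Lambda\rho_\mu/2$ of $x$ in $\Gamma_{k+1}$: its radius, name and seed, and the chain of a shortest path from $x$ to its center. There are $\exp(O(r^{1+2\theta}\log r))$ records.

Suppose that $x$ and $x'$ have the same record. The plaques of their recorded territories are reached by the same chains, which define paths of length $O(r^{1+\theta})$ in $\Gamma_{k+1}$. By~\ref{i: Reeb}, two of these chains have the same end when started at $x$ just when they do when started at $x'$. So we get a bijection $y\mapsto y'$ between the unions of the recorded territories. Let $y$ be within distance $r$ of $x$ in $\Gamma_k$. By~\ref{i: Reeb}, $y'$ is within distance $r$ of $x'$ in $\XX$, and hence within distance $C_1r$ in $\Gamma_{k+1}$. So all territories that contain $y$ or $y'$ are recorded, and therefore $\hat t_k(y)=\hat t_k(y')$ and $\nu_k(y)=\nu_k(y')$. By~\ref{i: Reeb} again, the edges of $\Gamma_k$ between such vertices are preserved. By symmetry, $x$ and $x'$ have the same $r$-pattern.

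As in Section~\ref{s: embedding}, this pattern determines the $R$-pattern of $(\Gamma_0,\hat t_0)$ for $R\le r_k/2$. So there are at most $\exp(CR^{1+2\delta})$ of the latter patterns for $R\le r_{l-1}/2$. Both $C$ and the finite set of possible values of $\hat t_0$ are independent of $l$. Claim~\ref{cl: reading} follows by taking a pointwise limit along a subsequence.

It remains to turn this reading into an atlas. Take a $C^\infty$ function $\psi:B_6\to[0,1]$, equal to $1$ on $B_3$ and supported in $B_{7/2}$. For $x\in\Gamma_0$, let $x^\circ=\varphi_{i(x)}^{-1}(B_4\times\{t(x)\})$, and define, in the chart $\varphi_{i(x)}$,
\[
\Psi_x(u,t)=\big(u,\ (1-\psi(u))\,t+\psi(u)\,\hat t_0(x)\big)\;.
\]
Let $\iota_0:M\to W$ be the inclusion. For the indices $i=1,2,\dots$ in turn, let $\iota_i=\Psi_x\iota_{i-1}$ on the sets $x^\circ$ with $i(x)=i$, and let $\iota_i=\iota_{i-1}$ elsewhere. If $\epsilon_0$ is small, these maps are $C^\infty$ and uniformly $C^1$ close to $\iota_0$. So, for $i=i(x)$, the restriction of $\pr_1\varphi_i\iota_{i-1}$ to $x^\circ$ has an inverse $\xi_x$ on $B_3$. The charts $\xi_x$ satisfy Definition~\ref{d: kappa}~(a), and $\iota_i\xi_x(u)=\varphi_i^{-1}(u,\hat t_0(x))$.

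Let $w\in\xi_x(B_3)$, $j>i(x)$ and $s\in\{3,7/2\}$. The following conditions are equivalent:
\begin{itemize}
\item $w\in y^\circ$ for some $y\in\Gamma_0$ of index $j$, and $\pr_1\varphi_j\iota_{j-1}(w)\in B_s$;
\item $x$ has a neighbor $y$ of index $j$ in $\Gamma_0$, and $\iota_{j-1}(w)\in\varphi_j^{-1}(B_s\times B'_3)$.
\end{itemize}
Indeed, the first one implies that the edge $(x,y)$ is solid. The second one implies that $w$ lies in a plaque of index $j$, which must be $y$ by regularity.

The case $s=7/2$ shows, by induction on $j$, that $\iota_j\xi_x$ is determined by the $1$-pattern of $(\Gamma_0,\hat t_0)$ at $x$. The case $s=3$ then shows the same for $\xi_y^{-1}\xi_x=\pr_1\varphi_j\iota_{j-1}\xi_x$, including its domain. Different charts with the same index are disjoint. Hence the nerve of our atlas, labeled by indices and changes of coordinates, is a subgraph of $\Gamma_0$ obtained by a rule of radius $2$. So the atlas is of finite type and has exponent $1+2\delta$. Since $\delta$ is arbitrarily small, $\kappa(M)\le1$.
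\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: examples}]
Let $\lambda=2^{1/\alpha}\in(1,2)$. For integers $s,j\ge1$, take the rooted binary tree with $j$ generations of edges. Number the generations by $i=0,\dots,j-1$, starting from the terminal vertices, and subdivide every edge of generation $i$ into $\lceil s\lambda^i\rceil$ edges. Attach two, three or four paths of length $s$ to each of the $2^j$ terminal vertices. The binary tree has fewer than $2^{2^j}$ automorphisms, so we get at least $(3/2)^{2^j}$ non-homeomorphic rooted trees, of diameter $O(s\lambda^j)$.

For all $s$ and $j$, join the roots of all of these trees to a ray, by stalks of length $js\lceil\lambda^j\rceil$. Let the gap on the ray before every stalk exceed the total size of that tree, the preceding trees, and their stalks. A subtree with $i$ generations has $O(s2^i)$ vertices, and diameter comparable to $s\lambda^i$. It follows that all balls of radius $R$ in the resulting one-ended tree have $O(R^\alpha)$ vertices.

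Replace every vertex of degree $k\le5$ with a fixed Riemannian $3$-sphere with $k$ holes, cylindrical near its boundary, and glue along the edges. We get a manifold $M$ diffeomorphic to $\R^3$, of bounded geometry and polynomial growth. It has linear filling length: the pieces and the gluing spheres are simply connected, so loops can be contracted as in the tree. Covering all pieces of the same kind by the same charts, we get an atlas of finite type. It has exponent $\alpha$, because there are only exponentially many labeled rooted trees with a given number of vertices. So $\kappa(M)\le\alpha$.

Now let $X$ be any atlas of finite type of $M$. Take two of the above trees with the same $s$ and $j$, and take charts that meet the pieces of their roots. Suppose that $X$ has the same $R$-pattern at these charts, where $R=Cs\lambda^j$, $C$ is large, and $j$ is much larger than $C$. The corresponding charts then define a diffeomorphism of bounded distortion between large neighborhoods of the two roots. It induces a coarse quasi-isometry between the two trees, prolonged by parts of their stalks, which preserves the roots and whose constants depend only on the atlas.

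Fix $s$ much larger than these constants. Then the coarse quasi-isometry sends every branch point near a branch point of the same degree, and it preserves their order along arcs. So the two rooted trees are homeomorphic. Therefore
\[
p_X(Cs\lambda^j)\ge(3/2)^{2^j}=(3/2)^{\lambda^{j\alpha}}
\]
for all large $j$, and $\kappa(M)\ge\alpha$.
\end{proof}

\end{document}
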